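# Optimal regularity for two membranes with different operators in the plane

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two planar membranes in contact, governed by two arbitrary uniformly elliptic linear operators with Hölder coefficients, are of class $C^{1,1}$. This is optimal and solves a problem raised by Caffarelli, De Silva and Savin. We also prove uniqueness of blow-ups at every contact point and regularity of the free boundary at nondegenerate points. The main tool is a new monotonicity formula.

## 1. Introduction

Two elastic membranes made of different materials, one lying above the other, are in equilibrium when
$$
\begin{gathered}
A_1:D^2u_1=f_1-\mu,\qquad A_2:D^2u_2=f_2+\mu,\\
w:=u_1-u_2\ge0,\qquad \mu\ge0,\qquad w\mu=0 .
\end{gathered}\tag{1}
$$
Here $A:X=\operatorname{tr}(AX)$, and $\mu$ is the unknown contact pressure. For constant $A_i$, this is the Euler–Lagrange system of $\sum_i\int \frac12A_i\nabla u_i\cdot\nabla u_i+f_iu_i$ under the constraint $u_1\ge u_2$.

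### Previous results

When the two operators coincide, $w$ solves an obstacle problem. Vergara-Caffarelli [VC] treated the linear case. Silvestre [Si] proved $C^{1,1}$ regularity and free boundary regularity for a common nonlinear operator.

Caffarelli, De Silva and Savin [CDS] studied different operators. They proved Hölder continuity in general, and higher regularity when the operators have different *orders*. For two second order operators, $w$ solves a fourth order equation, and they wrote:

> "even in the simplest case of two dimensions and two linear operators, say $\triangle$ and $\tilde\triangle:=\partial_{xx}+2\partial_{yy}$, the optimal regularity of the solutions seems to be a difficult problem."

Caffarelli, Duque and Vivas [CDV] considered a fully nonlinear version, without the balance of forces, for operators related by $G(X)=-F(-X)$. They proved $W^{2,p}$ estimates, and $C^{1,1}$ estimates for the Pucci pair. For linear operators their condition forces $F=G$.

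To our knowledge, nothing was known for (1) with general $A_1,A_2$ beyond the Hölder estimate of [CDS] and what standard arguments give: $W^{2,2}$ regularity and, in the plane, $W^{2,p}$ for some $p>2$. For the related equilibrium problem with anisotropic Coulomb kernels in dimension at least three, the recent work [BX] obtains $\mu\in L^2$.

### New results

We work in $B_1\subset\mathbb R^2$ and write $z=(x,y)$. Fix $\lambda,\gamma\in(0,1)$ and put $\sigma=\gamma/2<1/2$. Assume that the matrices $A_i(z)$ are symmetric and
$$\lambda I\le A_i\le\lambda^{-1}I,\qquad [A_i]_{C^\gamma}\le\lambda^{-1},\qquad f_i\in C^\gamma(B_1).$$
We assume no relation between $A_1$ and $A_2$, and no sign condition on the $f_i$.

**Theorem 1.** *If $u_1,u_2\in W^{2,2}(B_1)$ solve (1) almost everywhere, then*
$$\sum_i\|u_i\|_{C^{1,1}(B_{1/2})}\le C(\lambda,\gamma)\sum_i\big(\|u_i\|_{L^2(B_1)}+\|f_i\|_{C^\gamma(B_1)}\big).$$

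For constant $A_i$ and a unit vector $\nu$, put $\kappa(\nu)=\sum_i(A_i\nu\cdot\nu)^{-1}$. A *cone* is a pair $(w,\mu)$ that is either $(0,0)$ or one of the following, with $\alpha>0$:

- **type 0:** $(q,0)$, where $q\ge0$ is a nonzero quadratic form;
- **type 1:** $\big(\tfrac\alpha2\kappa(\nu)(z\cdot\nu)_+^2,\ \alpha\mathbf 1_{\{z\cdot\nu<0\}}\big)$;
- **type 2:** $(0,\alpha)$.

**Theorem 2.** *In the setting of Theorem 1, let $z_0\in\Lambda:=\{w=0\}$. As $r\to0$, the pair $\big(r^{-2}w(z_0+r\,\cdot),\mu(z_0+r\,\cdot)\big)$ converges to a cone for the matrices $A_i(z_0)$. The first component converges in $C^1_{\rm loc}$ and the second weakly. If the cone is nonzero, call its type the type of $z_0$.*

1. *A point of type 2 is interior to $\Lambda$.*
2. *Near a point of type 1, $\partial\Lambda$ is a $C^{1,\sigma}$ curve with $\Lambda$ on one side.*
3. *Near a point of type 0, all points of type 0 lie on one $C^{1,\sigma}$ curve.*

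**Corollary 3.** *Let $F_1,F_2\in C^{2,\gamma}_{\rm loc}(\mathbb R^2)$ satisfy $\lambda I\le D^2F_i\le\lambda^{-1}I$, and let $f_i\in C^\gamma$. Then local $H^1$ minimizers of $\sum_i\int F_i(\nabla u_i)+f_iu_i$ subject to $u_1\ge u_2$ are $C^{1,1}_{\rm loc}$.*

This includes the pair $\triangle,\tilde\triangle$ above.

Theorem 1 is optimal. For constant $A_i$, the functions $u_i=(-1)^{i+1}(z\cdot\nu)_+^2/(2A_i\nu\cdot\nu)$ solve (1) with $f_1=-f_2=1$ and are not $C^2$. Where the blow-up is zero, the contact set can be arbitrary, as in [CDV]: take $u_2=\mu=0$ and any smooth $u_1\ge0$. Our method is two-dimensional, and we do not settle higher dimensions.

### Method

We first show that global solutions of quadratic growth are concave in one variable and convex in the other. For such solutions we find a monotonicity formula, (8) below. It is suggested by the partial Legendre transform, which turns the equations into Monge–Ampère equations, and it is a relative of the formulas of Yuan [Y] and Collins–Tong [CT]. The formula implies that the type can only increase as one zooms in. A three-annulus argument in the spirit of Simon [Sm] then shows that the distance to the cones is summable over dyadic scales. Finally we sum the increments of the averaged Hessian, an idea also used in [ALS].

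## 2. Basic estimates

We use the following planar estimate [Ca]. There is $p=p(\lambda)>2$ such that, for measurable $a$ with $\lambda I\le a\le2\lambda^{-1}I$, for $u\in W^{2,2}_{\rm loc}(B_R)$ and for $r<R$,
$$\|u\|_{W^{2,p}(B_r)}\le C_{\lambda,r,R}\big(\|u\|_{L^2(B_R)}+\|a:D^2u\|_{L^p(B_R)}\big).\tag{2}$$
It applies to both functions in (1). Indeed, $D^2u_1=D^2u_2$ a.e. on $\Lambda$, so $(A_1+A_2):D^2u_i=f_1+f_2$ there, while $A_i:D^2u_i=f_i$ elsewhere.

**From now until Section 7 the matrices $A_i$ are constant.** Write $L_i=A_i:D^2$, $L_0=L_1+L_2$ and $|\xi|_A^2=A\xi\cdot\xi$. Eliminating $u_1,u_2$ from (1) gives an equation for the pair $U=(w,\mu)$:
$$L_1L_2w+L_0\mu=\textstyle\sum_{j,k}\partial_{jk}E_{jk}.\tag{3}$$
Here $E=f_1A_2-f_2A_1$, up to a constant matrix. We call $E$ the *error*.

A *solution* is a pair $U\in W^{2,p}\times L^p$ that satisfies (3) with $E\in L^p$, together with
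$$w\ge0=w(0),\qquad\mu\ge0,\qquad w\mu=0.$$
A *global solution* is a solution in every ball, with $E=0$. Cones are global solutions.

Set $U_r=(r^{-2}w(r\,\cdot),\mu(r\,\cdot))$; its error is $E(r\,\cdot)$. Define
$$\|U\|=\|w\|_{L^2(B_1)}+\|\mu\|_{H^{-2}(B_1)},\qquad \|U\|_*=\|w\|_{H^1(B_1)}+\|\mu\|_{H^{-1}(B_1)},$$
where $H^2_0$ is normed by $\|D^2\cdot\|_{L^2}$. Sets bounded for $\|\cdot\|_*$ are precompact for $\|\cdot\|$. We write $\widehat U=U/\|U\|$, $N(r)=\|U_r\|$ and
$$U^k=U_{2^{-k}},\quad N_k=\|U^k\|,\quad d_k=\min_{V\text{ cone}}\|U^k-V\|,\quad \delta_k=\frac{d_k}{N_k}\le1,\quad e_k=\|E(2^{-k}\cdot)\|_{L^p(B_1)}.$$
Every pair satisfies $\|U_r\|\le r^{-3}\|U\|$ for $r\le1$, and cones are scale invariant. Hence
$$N_{k+1}\le8N_k,\qquad\|U^{k+1}-U^k\|\le9d_k.\tag{4}$$

Fix a cutoff $\zeta\in C_c^\infty(B_{3/4})$ equal to $1$ on $B_{1/2}$.

**Lemma 4.** *Let $U$ satisfy (3) in $B_1$, with $\|U\|_*<\infty$. Put $Q=\|U\|+\|E\|_{L^p(B_1)}$.*

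*(a) $c\|U_{1/2}\|_*^2\le\langle\mu,\zeta^2w\rangle+CQ^2$.*

*(b) The quantity $\langle\mu,\zeta^2w\rangle$ is lower semicontinuous along sequences of such pairs that converge weakly in $H^1\times H^{-1}$, provided the matrices converge and the errors tend to $0$ in $L^p$.*

*(c) If $U$ is a solution, then $\|w\|_{W^{2,p}(B_{1/2})}+\|\mu\|_{L^p(B_{1/2})}\le CQ$.*

*Proof.* Solve $L_1^2\psi=-\mu$ with $\psi\in H^2_0(B_1)$. Put $v_1=L_1\psi$, $v_2=v_1-w$ and $g=L_2v_2-\mu$. Then $L_1v_1=-\mu$, so $v_i\in H^1_{\rm loc}$. Also $\|v_i\|_{L^2}+\|g\|_{H^{-2}}\le C\|U\|$.

By (3), $L_1g=-\sum\partial_{jk}E_{jk}$. Thus $g$ is a singular integral of $E$ plus an $L_1$-harmonic function, and $\|g\|_{L^p(B_{3/4})}\le CQ$. Integration by parts gives
$$\langle\mu,\zeta^2w\rangle=\sum_i\int\big(|\nabla(\zeta v_i)|^2_{A_i}-v_i^2|\nabla\zeta|_{A_i}^2\big)+\int\zeta^2gv_2 .$$
This proves (a). It also proves (b), because along such a sequence the $v_i$ converge strongly in $L^2(B_1)$ and $g$ converges weakly in $L^2(B_{3/4})$. For (c), note that $(v_1,v_2)$ solves (1) with forces $(0,g)$, and apply (2). ∎

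We say that $U_\ell\to U$ if the matrices converge and $\|(U_\ell-U)_r\|\to0$ for every $r>0$. Consider solutions on balls exhausting $\mathbb R^2$, with $N(r)$ bounded for each $r$ and errors tending to $0$ in $L^p_{\rm loc}$. By (c), a subsequence converges to a global solution. It also converges weakly in $W^{2,p}_{\rm loc}\times L^p_{\rm loc}$.

## 3. Positivity and doubling

Put $X_1=\mu+L_2w$ and $X_2=\mu+L_1w$.

**Lemma 5.** *A global solution with $\sup_{r\ge1}N(r)<\infty$ satisfies $L_1w\ge0$ and $L_2w\ge0$.*

*Proof.* Let $\omega_s$ be the uniform probability density on the ellipse $\{A_2^{-1}z\cdot z<s^2\}$. By the mean value formula there is a kernel $\Gamma_s$, with $0\le\Gamma_s\le C\log_+(Cs/|z|)$, such that $\Gamma_s*L_2h=\omega_s*h-h$ for every distribution $h$.

Equation (3) reads $L_1X_1=-L_2\mu$. So the continuous function $Y=\Gamma_s*X_1$ satisfies
$$Y=\omega_s*w-w+\Gamma_s*\mu,\qquad L_1Y=\mu-\omega_s*\mu .$$
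Thus $Y\ge0$ on $\{w=0\}$, and $L_1Y\le0$ in $\{w>0\}$. Hence $Y^-$ is $L_1$-subharmonic in $\mathbb R^2$. Dividing by $\int\Gamma_s$ and letting $s\to0$, we find that $X_1^-$ is $L_1$-subharmonic.

By Lemma 4(c), the averages of $X_1^-$ over large balls are bounded. So $X_1^-$ is bounded, hence constant. If this constant were positive, $w$ would be strictly $L_2$-superharmonic, contradicting $w\ge0=w(0)$. Therefore $X_1\ge0$.

Now $L_2w=X_1$ on $\{w>0\}$, and $L_2w=0$ a.e. elsewhere, so $L_2w\ge0$. The argument for $L_1w$ is symmetric. ∎

Let $\mathcal G$ be the class of nonzero global solutions with $L_1w\ge0$ and $L_2w\ge0$. No growth condition is imposed.

**Lemma 6.** *For $U\in\mathcal G$, with constants and an exponent $\beta>0$ depending only on $\lambda$,*
$$N(r)\simeq r^{-2}\int_{B_r}X_i,\qquad N(2r)\simeq N(r),\qquad s^2N(s)\le C(s/r)^\beta\, r^2N(r)\quad(s\le r).$$

*Proof.* We use the doubling argument for nonnegative adjoint solutions (compare [FS]). Let $a=A_1+A_2$ on $\{w=0\}$ and $a=A_1$ elsewhere. Then (3) says that $\int X_1\,a:D^2\varphi=0$ for all $\varphi\in C^2_c$.

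Take $\varphi=(9-|z|^2)_+^k$ with $k$ large. Then $a:D^2\varphi\ge0$ outside $B_1$, and $a:D^2\varphi\ge c$ on $B_2\setminus B_1$. After translating and scaling,
$$\int_{B_{2r}(z)}X_1\le C\int_{B_r(z)}X_1\qquad\text{for all }z,r.$$
Since $B_{2r}\setminus B_r$ contains a ball of radius $r/2$, this also gives $\int_{B_s}X_1\le C(s/r)^\beta\int_{B_r}X_1$ for $s\le r$. Consequently
$$(\omega_r*w)(0)=(\Gamma_r*L_2w)(0)\le C\int_{B_r}X_1 .$$
As $w$ is nonnegative and $L_2$-subharmonic, we get $\sup_{B_r}w\le C\int_{B_r}X_1$. Together with $L^1\subset H^{-2}$, this gives $r^2N(r)\le C\int_{B_r}X_1$. The reverse inequality follows from doubling and Lemma 4(c). The same argument applies to $X_2$, and the other two assertions follow. ∎

In particular, the set $\mathcal K$ of all $U\in\mathcal G$ with $\|U\|=1$, with the matrices allowed to vary, is compact.

## 4. The monotonicity formula

**Proposition 7.** *Let $U\in\mathcal G$. There are $i\le j$ such that every limit point of $\widehat{U_r}$ as $r\to\infty$ is a cone of type $i$, and every limit point as $r\to0$ is a cone of type $j$. If $i=j$, then $U$ is a cone.*

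*Proof.* The statement is invariant under linear changes of variables, which change $N(r)$ only by bounded factors, by Lemma 6. The matrices are fixed in this proof, and constants may depend on them.

**Step 1: recognizing cones.** Suppose a global solution is scale invariant, and $w$ is a quadratic form on each component of $\{w>0\}$. We claim that it is a cone.

If $w\equiv0$, then $\mu$ is $L_0$-harmonic and $0$-homogeneous, hence constant. If $w>0$ off the origin, we have a cone of type 0. Otherwise, each of the quadratic forms vanishes with its gradient on a ray. So each component is a half-plane, and $w$ depends on a single variable $z\cdot\nu$. Then (3) reads $L_0(\mu+w''/\kappa(\nu))=0$. Hence $\mu+w''/\kappa(\nu)$ is constant, which gives a cone of type 0 or 1.

**Step 2: proportional matrices.** If $A_2=tA_1$, then $\mu+\frac t{1+t}L_1w$ is nonnegative and $L_1$-harmonic. It is therefore constant, and positive by Lemma 6. After a linear change of variables and a normalization, $\Delta w=\mathbf 1_{\{w>0\}}$, the function $\mu$ is a multiple of $1-\Delta w$, and $N(r)\simeq1$.

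Weiss's energy [W]
$$r^{-4}\int_{B_r}(|\nabla w|^2+2w)-2r^{-5}\int_{\partial B_r}w^2$$
is nondecreasing, and is constant exactly when $w$ is $2$-homogeneous. So the limit points are homogeneous, and they are cones by Step 1. On types $0,1,2$ the energy equals $\pi/8,\ \pi/16,\ 0$. The proposition follows in this case.

**Step 3: potentials.** From now on $A_1,A_2$ are not proportional. We may assume
$$L_i=a_i\partial_{xx}+b_i\partial_{yy},\qquad a_1b_2>a_2b_1.$$
Solve $L_1v_1=-\mu$ in $\mathbb R^2$. By (3), $L_2v_1-X_1$ is $L_1$-harmonic. On entire $L_1$-harmonic functions, $L_2$ acts as a nonzero multiple of $\partial_{xx}$, and so is onto. We can therefore arrange that $L_2v_1=X_1$. With $v_2=v_1-w$, we have $v_i\in W^{2,p}_{\rm loc}$ and
$$L_1v_1=-\mu,\qquad L_2v_1=X_1,\qquad L_1v_2=-X_2,\qquad L_2v_2=\mu .$$
The pair $(v_1,v_2)$ is unique up to a common element of $\operatorname{span}\{1,x,y,xy\}$. We normalize it by $v_i(0)=0$, $\nabla v_i(0)=0$ and $\int_{B_1}\partial_{xy}v_1=0$.

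The operators $\partial_{xx}$ and $\partial_{yy}$ are positive multiples of $b_2L_1-b_1L_2$ and $a_1L_2-a_2L_1$ respectively. Since $0\le\mu\le X_i$, we obtain
$$-\partial_{xx}v_i\simeq X_i\simeq\partial_{yy}v_i.\tag{5}$$
So each $v_i$ is concave in $x$ and convex in $y$.

Along a convergent sequence in $\mathcal G$, (5) bounds $\nabla\partial_{xy}v_i$ in $W^{-1,p}$ on every ball. By Nečas's inequality and the normalization, $\partial_{xy}v_i$ is then bounded in $L^p$. By uniqueness, the potentials converge weakly in $W^{2,p}_{\rm loc}$, and hence in $C^1_{\rm loc}$.

**Step 4: an intrinsic squared distance.** Let $Z=y\partial_y-x\partial_x$, and define
$$\phi_i=Zv_i,\qquad\rho_i=b_i\partial_{yy}v_i-a_i\partial_{xx}v_i\ge0,\qquad\chi_i=z\cdot\nabla v_i-2v_i .$$
None of these changes if a multiple of $xy$ is added to $v_i$. The map $(-\partial_xv_i,\partial_yv_i)$ is monotone and vanishes at $0$, so $\phi_i\ge0$.

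Suppose $\phi_i(z_0)=0$ for some $z_0\ne0$. Then, for some $t$, the function $v=v_i-txy$ has critical points at both $0$ and $z_0$. The critical points of a concave–convex function form a convex set, so $\nabla v$ vanishes on a segment. But (5) gives $|D^2v|^2\le-C\det D^2v$, and $X_i\not\equiv0$. Hence $(v_x,-v_y)$ is a nonconstant quasiregular map. Its zeros are isolated by Stoïlow's factorization [AIM], a contradiction.

Thus $\phi_i>0$ off the origin. Compactness of $\mathcal K$ and scaling give $\phi_i(z)\simeq|z|^2N(|z|)$. By Lemma 6, each set $\{\phi_i\le h\}$ is bounded, uniformly when $\|U\|=1$.

**Step 5: the formula.** Let $\eta(t)=(1-t)_+^2$, and define
$$\Theta_U(h)=\frac1h\sum_{i=1}^2\int_{\mathbb R^2}\rho_i\,\eta(\phi_i/h),\qquad h>0 .$$
Direct computation gives the following identities, the first in distributions and the second a.e.:
$$L_i\phi_i=Z(L_iv_i)+2\rho_i,\tag{6}$$
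$$|\nabla\phi_i|^2_{A_i}=|\nabla\chi_i|_{A_i}^2+2\rho_i\phi_i-2(L_iv_i)\,(2xy\,\partial_{xy}v_i-z\cdot\nabla v_i).\tag{7}$$
To check (7), drop the index and note that
$$\phi_x^2-\chi_x^2=-4xv_{xx}(yv_{xy}-v_x),\qquad\phi_y^2-\chi_y^2=-4yv_{yy}(xv_{xy}-v_y).$$

Test (6) with the compactly supported $W^{1,p}$ function $\psi_i=\eta(\phi_i/h)$. Since $Z$ is divergence free,
$$\int h^{-1}\eta'(\phi_i/h)|\nabla\phi_i|_{A_i}^2+2\rho_i\,\eta(\phi_i/h)=\int(L_iv_i)\,Z\psi_i .$$
Insert (7) and sum over $i$. All terms containing $L_iv_i=\mp\mu$ cancel, because $v_1$ and $v_2$ have the same first and second derivatives a.e. on $\{\mu>0\}$. What remains is
$$\boxed{\ \Theta_U'(h)=\frac1{2h^3}\sum_{i=1}^2\int\eta'(\phi_i/h)\,|\nabla\chi_i|_{A_i}^2\ \le\ 0.\ }\tag{8}$$

If $\Theta_U$ is constant, then $\chi_i\equiv0$, so each $v_i$ is $2$-homogeneous. Being $L_i$-harmonic on each component of $\{w>0\}$, it is a quadratic form there. By Step 1, $U$ is a cone.

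**Step 6: conclusion.** By Steps 3 and 4, $\Theta_U(h)$ is continuous in $U\in\mathcal G$. It scales as
$$\Theta_{\widehat{U_r}}(h)=\Theta_U\big(r^2N(r)h\big).$$
By Lemma 6, $r^2N(r)$ tends to $0$ as $r\to0$ and to $\infty$ as $r\to\infty$. Hence each limit point of $\widehat{U_r}$ has constant $\Theta$, equal to $\Theta_U(0+)$ or $\Theta_U(\infty)$ respectively, and so is a cone.

It remains to show that, on cones, $\Theta$ depends only on the type and increases strictly with it. The potentials of a cone are quadratic forms on each of two complementary half-planes.

Let $v$ be a quadratic form with $v_{xx}=-s<0$, $v_{yy}=t>0$ and $av_{xx}+bv_{yy}=0$. Then $Zv=sx^2+ty^2$ and $bv_{yy}-av_{xx}=2\sqrt{abst}$. On a half-plane $H$ with $0\in\partial H$, we get
$$\frac1h\int_H(bv_{yy}-av_{xx})\,\eta(Zv/h)=\frac\pi3\sqrt{ab}.$$
So a half-plane where $w>0$ contributes $\frac\pi3\big(\sqrt{a_1b_1}+\sqrt{a_2b_2}\big)$ to $\Theta$. On a half-plane where $w=0$, the function $v_1=v_2$ is $L_0$-harmonic, and the contribution is $\frac\pi3\sqrt{(a_1+a_2)(b_1+b_2)}$. The second number is strictly larger, by Cauchy–Schwarz and $a_1b_2\ne a_2b_1$. A cone of type $j$ has exactly $j$ half-planes of the second kind. ∎

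## 5. Solutions close to a cone

**Lemma 8.** *There are $\varepsilon>0$ and $J\in\mathbb N$, depending only on $\lambda$ and $\sigma$, such that no solution in $B_{2^J}$ satisfies $0<\delta_0\le\varepsilon$ together with*
$$N_j>0,\qquad\delta_j\le2^{\sigma|j|}\delta_0,\qquad e_j/N_j\le\varepsilon\delta_0\qquad\text{for all }|j|\le J .$$

*Proof.* Otherwise there is a sequence of such solutions with $\varepsilon\to0$ and $J\to\infty$. We omit the sequence index and pass to subsequences freely.

Normalize $N_0=1$, put $t=d_0\to0$, and let $V=(w_V,\mu_V)$ be a nearest cone. We may assume that the matrices converge, that $V$ has a fixed type, and that $V$ converges to a cone of that type.

Set $\tilde U=(\tilde w,\tilde\mu)=(U-V)/t$. It satisfies (3) with errors tending to zero. By (4), for each $j\in\mathbb Z$ we have $N_j\to1$ and $\limsup\|\tilde U^j\|\le C2^{\sigma|j|}$. Moreover
$$\tilde\mu\tilde w=-t^{-2}(w\mu_V+w_V\mu)\le0.$$
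Lemma 4(a), applied at each scale, therefore gives
$$\int_{B_R}(w\mu_V+w_V\mu)=O(t^2)\quad\text{for every }R.\tag{9}$$
It also shows that $\tilde U$ converges weakly in $H^1_{\rm loc}\times H^{-1}_{\rm loc}$ to a pair $\bar U=(\bar w,\bar\mu)$ with
$$L_1L_2\bar w+L_0\bar\mu=0,\qquad\|\bar U_r\|_*\le C\max(r^\sigma,r^{-\sigma})\quad(r>0).\tag{10}$$
By compactness, $\|U-V-t\bar U\|=o(t)$. We will show that $V+t\bar U$ is within $o(t)$ of a cone. This contradicts $d_0=t$.

**Type 2.** By (9), $\bar w=0$. By (10), $\bar\mu$ is $L_0$-harmonic with sublinear growth, hence constant. So $V+t\bar U$ is a cone.

**Type 1.** Rotate so that the limiting normal is $(0,1)$. By (9), $\bar w=0$ in $\{y<0\}$ and $\bar\mu=0$ in $\{y>0\}$.

Any pair in $H^1_{\rm loc}\times H^{-1}_{\rm loc}$ with these two properties has $\langle\mu,\zeta^2w\rangle=0$, since $\zeta^2w\in H_0^1(\{y>0\})$. Apply Lemma 4(a) to difference quotients in $x$. It shows that $\partial_x\bar U$ is again such a pair, and that
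$$\|(\partial_x\bar U)_r\|_*\le Cr^{-1}\|\bar U_{2r}\|_*.$$
Four iterations give $\|\partial_x^4\bar w\|_{L^2(B_r)}\le Cr^{\sigma-1}$ for large $r$. Hence $\bar w=\sum_{k\le3}x^kw_k(y)$.

In $\{y>0\}$ we have $L_1L_2\bar w=0$. By descending induction on $k$, each $w_k$ is a polynomial there. The bounds (10) at $0$ and $\infty$, and the vanishing trace on $\{y=0\}$, force $\bar w=(c_1x+c_2y)y_+$.

Cones of type 1 depend on $(\alpha,\nu)$ in a $C^1$ way for the norm $\|\cdot\|$, and the derivative is also continuous in the matrices. The first components of the tangent vectors at the limit cone span $xy_+$ and $y_+^2$. Subtracting a tangent vector from $\bar U$ thus leaves a pair $(0,\mu')$, with $L_0\mu'=0$ and $\mu'=0$ in $\{y>0\}$. So $\mu'=0$, and $\bar U$ is a tangent vector, as required.

**Type 0.** Rotate each solution so that $w_V=sx^2+by^2$ with $0\le s\le b$. Then $b\simeq1$. By (9), $\bar\mu$ is a nonnegative measure supported on the axis $\{y=0\}$.

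Suppose first that $s/t\to\infty$. Then (9) shows that $\bar\mu$ is supported at the origin. As $\bar\mu\in H^{-1}_{\rm loc}$, it vanishes. By (10), $\bar w$ is a quadratic form. Then $w_V+t\bar w\ge0$ eventually, and we are done.

Otherwise $s/t\to s_0<\infty$. The functions $(w-by^2)/t$ converge weakly to $W=\bar w+s_0x^2$. They are nonnegative on the axis, and their products with $\tilde\mu$ are nonpositive. By Lemma 4(b),
$$W\ge0\ \text{ on the axis},\qquad\langle\bar\mu,\zeta(\cdot/R)^2W\rangle\le0\ \text{ for all }R.\tag{11}$$
We show that $\bar\mu=0$ by reducing to the Signorini problem.

Let $G_A$ be the logarithmic fundamental solution of $-A:D^2$. Choose its additive constant so that $G_A=(\det A)^{-1/2}G_I$ on the axis. Define
$$P_A(z)=\int\big[G_A(z-\xi)-\mathbf 1_{\{|\xi|>1\}}T_\xi(z)\big]\,d\bar\mu(\xi),$$
where $T_\xi$ is the second order Taylor polynomial of $G_A(\cdot-\xi)$ at $0$. By (10), $\bar\mu(B_R)\le CR^{2+\sigma}$ for $R\ge1$. So the integral converges, and the mean of $|P_A|$ on $B_R$ is $O(R^{2+\sigma}\log R)$. Also $P_A\in H^1_{\rm loc}$, because $\bar\mu\in H^{-1}_{\rm loc}$.

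The function $W-P_{A_1}-P_{A_2}$ is annihilated by $L_1L_2$, so it is a polynomial of degree at most two. On the axis, $P_{A_1}+P_{A_2}=c_0P_I$ with $c_0=\sum_i(\det A_i)^{-1/2}$. Add to $c_0P_I$ a harmonic polynomial of degree at most two, even in $y$, so that the resulting function $S$ has the same trace as $W$.

Then $S$ is even in $y$ and $-\Delta S=c_0\bar\mu$. By (11), $S$ solves the Signorini problem with zero obstacle. Such solutions are $C^1$ up to the axis from each side, and $\sup_{B_R}|\nabla S|\le CR^{-3}\|S\|_{L^1(B_{2R})}$ [PSU, Chapter 9]. On the axis, with derivatives taken from above,
$$S_xS_y=0,\qquad c_0\bar\mu=-2S_y\,dx .$$

Hence $\Phi=(S_x-\mathrm iS_y)^2$, which is holomorphic in $\{y>0\}$, is real on the axis. It extends to an entire function of growth $o(R^3)$, since $\sigma<1/2$. So $\Phi$ is a real polynomial of degree at most two.

Now use (10) as $r\to0$. It gives $S(0)=0$. Since $S\ge0$ on the axis, $S_x(0)=0$, and so $\Phi(0)\le0$. It also gives
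$$\int_{-r}^r\sqrt{\Phi^-}\,dx\le C\bar\mu(B_r)\le Cr^{2-\sigma}=o(r^{3/2}).$$
Therefore $\Phi(0)=\Phi'(0)=0$. It follows that $S_y(x,0^+)$ is a multiple of $x$. Being nonpositive, it vanishes, so $\bar\mu=0$.

By (10), $W$ is now a quadratic form, and $W(x,0)\ge0$. We have $V+t\bar U=(by^2+tW,0)+o(t)$, and $by^2+tW+Ct^2x^2\ge0$ for a suitable $C$. This completes the proof. ∎

## 6. Summability over scales

Let $U$ be a solution in $B_1$, and put $M_k=\max(1,N_0,\dots,N_k)$. Fix $C_H\ge1$ and assume
$$N_0\le C_H,\qquad e_k\le C_H2^{-\sigma k}M_k\quad(k\ge0).\tag{H}$$
Constants in this section may depend on $\lambda$, $\sigma$ and $C_H$.

**Proposition 9.** *For each $\theta\in(0,1]$ there are $K,C,\tau>0$ such that the following holds whenever (H) holds, $m\ge K$ and $N_m\ge\theta M_m$.*

*(a) We have $C^{-1}N_m\le N_k\le CN_m$ for $k\ge m$, and $\sum_{k\ge m}\delta_k\le C$. In particular, by (4), $U^k$ converges to a nonzero cone $U^\infty$.*

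*(b) Suppose also that $\widehat{U^m}$ is within $\tau$ of a cone of type $i$. Then either $U^\infty$ has type greater than $i$, or it has type $i$ and $\delta_k\le C2^{-\sigma(k-m)}$ for all $k\ge m$.*

*Proof.* Take any sequence of such solutions with $m\to\infty$, and, for (b), with $\tau\to0$. It suffices to prove the conclusions along a subsequence, with $C$ independent of the term. We omit the sequence index and pass to subsequences freely.

**Step 1: a window of scales.** For $R>1$, let $I$ be the maximal interval of integers starting at $m$ on which $R^{-1}\le N_k/N_m\le R$. On $I$ we have $M_k\le R^2\theta^{-1}N_k$.

Fix $R$ and choose any $k\in I$ for each term of the sequence. By (H), a subsequence of $\widehat{U^k}$ converges to a global solution with $\sup_{r\ge1}N(r)<\infty$. By Lemma 5, the limit belongs to $\mathcal K$. Our notion of convergence is metrizable, so we can let $R\to\infty$ so slowly that:

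- (i) for every choice of $k\in I$, a subsequence of $\widehat{U^k}$ converges to some $G\in\mathcal K$;
- (ii) $e_k/N_k\le2^{-\sigma(k-m)}$ for all $k\in I$.

In (i) we also have $\widehat{U^{k+n}}\to\widehat{G^n}$ for each $n\in\mathbb Z$. By Lemma 6, eventually $N_{k+1}\ge cN_k$ for all $k\in I$.

**Step 2: there are boundedly many bad scales.** Take $\varepsilon$ and $J$ from Lemma 8. Call $k$ *good* if $\delta_k\le\varepsilon$, and *bad* otherwise. Unit cones of different types are uniformly separated. After decreasing $\varepsilon$, each good index therefore has a well-defined type. By (4), consecutive good indices have the same type.

Let $k_1$ be the first bad index in $I$, if there is one. The limit $G_1$ of $\widehat{U^{k_1}}$ is not a cone. By Proposition 7, its types at infinity and at zero satisfy $i_1<j_1$. Fix $n_1$ such that $\widehat{G_1^n}$ is within $\varepsilon/2$ of a cone of type $j_1$ for all $n\ge n_1$.

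Let $k_2$ be the first bad index in $I$ after $k_1+n_1$, if there is one. Then $k_2-k_1\to\infty$, and all indices in $[k_1+n_1,k_2)$ are good of type $j_1$. So the limit $G_2$ of $\widehat{U^{k_2}}$ has type $j_1$ at infinity. Since it is not a cone, it has type $j_2>j_1$ at zero. Define $n_2$ in the same way.

A bad index in $I$ after $k_2+n_2$ would give a chain $i_1<j_1<j_2<j_3$. This is impossible, as there are only three types. Hence the number of bad indices in $I$ stays bounded.

**Step 3: decay away from bad scales.** Let $\mathcal S$ consist of the bad indices of $I$ and the finite endpoints of $I$. We claim that
$$\delta_k\le C2^{-\sigma\operatorname{dist}(k,\mathcal S)}\qquad(k\in I).\tag{12}$$
Assume $\delta_k>0$, and let $j\in I$ maximize $2^{-\sigma|j-k|}\delta_j$. Then
$$\delta_k\le2^{-\sigma|j-k|}\delta_j,\qquad\delta_{j'}\le2^{\sigma|j'-j|}\delta_j\quad\text{for all }j'\in I .$$
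If $\operatorname{dist}(j,\mathcal S)\le J$, then (12) follows from $\delta_j\le1$. Otherwise, Lemma 8 applied to $U^j$ gives some $j'$ with $|j'-j|\le J$ and $e_{j'}/N_{j'}>\varepsilon\delta_j$. By (ii), $\delta_j\le C2^{-\sigma(j-m)}$. Since $m\in\mathcal S$, (12) follows again.

**Step 4: conclusion.** Steps 2 and 3 give $\sum_{k\in I}\delta_k\le C$. On $I$ we have $|N_{k+1}/N_k-1|\le9\delta_k$ and $N_{k+1}/N_k\ge c$. Hence $|\log(N_{k+1}/N_m)|\le C$ for all $k\in I$. Since $R\to\infty$, eventually $I=[m,\infty)$. This proves (a).

For (b), if there is no bad index, then all indices in $I$ have type $i$, and (12) is the required estimate. If there is one, then $k_1-m\to\infty$, because $\widehat{U^m}$ converges to a cone. So $i_1=i$, and $U^\infty$ has type $j_1$ or $j_2$, which exceeds $i$. ∎

**Corollary 10.** *Under (H), $\sup_kN_k+\sum_kd_k\le C$.*

*Proof.* First take $\theta=1$. By (4), $M_K\le8^KC_H$. If $N_m>M_K$ for some $m>K$, then the first such $m$ satisfies $N_m=M_m\le8M_K$, and Proposition 9(a) applies. In either case $\sup_kM_k\le C_0$.

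Dividing $U$ by $C_HC_0$, we may assume that $N_0\le1$ and $e_k\le2^{-\sigma k}$. These conditions imply (H). Now take $\theta=1/(2C_0)$ and a corresponding integer $K\ge1/\sigma$.

If $N_K\ge1/2$, then Proposition 9(a) gives $\sum d_k\le C$. Otherwise $\sum_{k<K}d_k\le KC_0$, and $2U^K$ satisfies the same two normalized conditions. Repeating this alternative bounds $\sum d_k$ by a geometric series. ∎

## 7. Proofs of the main results

### Proof of Theorem 1

Normalize the sum of norms on the right-hand side to be at most $1$. By (2), $\|u_i\|_{W^{2,p}(B_{7/8})}\le C$.

**Step 1: freezing the coefficients.** Fix $z_0\in B_{3/4}$ and put $L_i=A_i(z_0):D^2$. Then
$$L_iu_i=f_i(z_0)+g_i+(-1)^i\mu,\qquad g_i=f_i-f_i(z_0)+(A_i(z_0)-A_i):D^2u_i .$$
So (3) holds with $E=g_1A_2(z_0)-g_2A_1(z_0)$.

Let $[h]_r$ denote the $L^p$ mean of $h$ on $B_r(z_0)$, and put $H(r)=1+\sum_i[D^2u_i]_r$. Then $[g_i]_r\le Cr^\gamma H(r)$. Suppose that some function $n\ge0$ satisfies
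$$[\mu]_{r/2}\le C\big(n(r)+r^\gamma H(r)\big)\qquad(r\le1/8).\tag{13}$$
In $B_{r/2}(z_0)$, split $u_i$ into the potential of $L_iu_i$ and an $L_i$-harmonic function. For $s\le1/4$, the Calderón–Zygmund and interior estimates give
$$H(sr)\le C_1H(r)+C_s\big(1+n(r)+r^\gamma H(r)\big),$$
with $C_1$ independent of $s$. Choose a dyadic $s$ with $2C_1\le s^{-\sigma}$, and then $r_0\le1/8$ with $C_sr_0^\gamma\le C_1$. Put $r_k=2^{-k}r_0$. Iteration gives $H(r_k)\le C2^{\sigma k}\big(1+\max_{j\le k}n(r_j)\big)$. Since $\gamma=2\sigma$,
$$[g_i]_{r_k}\le C2^{-\sigma k}\Big(1+\max_{j\le k}n(r_j)\Big).\tag{14}$$

**Step 2: the pressure is bounded.** Write $U_{z,r}=(r^{-2}w(z+r\,\cdot),\mu(z+r\,\cdot))$. If $z_0\in\Lambda$, Lemma 4(c) gives (13) with $n(r)=\|U_{z_0,r}\|$. By (14), $U_{z_0,r_0}$ satisfies (H). Corollary 10 gives
$$\sup_kN_k(z_0)+\sum_kd_k(z_0)\le C\qquad(z_0\in\Lambda\cap B_{3/4}),\tag{15}$$
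where $N_k(z_0)$ and $d_k(z_0)$ refer to $U_{z_0,r_0}$. By Lemma 4(c) again, $[\mu]_{r_k/2}\le C$. Since $\mu$ vanishes off $\Lambda$, Lebesgue's differentiation theorem gives $\mu\le C$ a.e. in $B_{3/4}$.

**Step 3: the Hessians are bounded.** Let $z_0\in B_{1/2}$ be arbitrary. Now (13) holds with $n\equiv1$, so $[g_1]_{r_k}\le C2^{-\sigma k}$.

Let $\omega\in C_c^\infty(B_{1/2})$ be a probability density that is a function of $A_1(z_0)^{-1}z\cdot z$. By Newton's theorem, $\omega-4\omega(2\,\cdot)=L_1\psi$ for an even function $\psi\in C_c^\infty(B_{1/2})$. Put $\Pi_k=\int\omega(z)D^2u_1(z_0+r_kz)\,dz$. Integration by parts gives
$$\Pi_k-\Pi_{k+1}=\int D^2\psi(z)\,(g_1-\mu)(z_0+r_kz)\,dz .$$
The terms containing $g_1$ are summable.

Let $\varrho=\operatorname{dist}(z_0,\Lambda)$. The term containing $\mu$ vanishes if $r_k\le2\varrho$. Otherwise, let $z_1$ be a nearest contact point and put $\xi=(z_0-z_1)/r_k$, so that $|\xi|<1/2$. Up to sign, the term equals
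$$\big\langle\mu(z_1+r_k\,\cdot),\,D^2\psi(\cdot-\xi)\big\rangle .$$
Let $V$ be a cone nearest to $U_{z_1,r_k}$. Replacing $\mu(z_1+r_k\,\cdot)$ by $\mu_V$ costs at most $Cd_k(z_1)$. Since $|\mu_V|\le C$, replacing $\xi$ by $0$ then costs at most $C\varrho/r_k$. Finally $\int\mu_VD^2\psi=0$, because $D^2\psi$ is even with mean zero and the even part of $\mu_V$ is constant.

By (15), $\sum_k|\Pi_k-\Pi_{k+1}|\le C$. Hence $|D^2u_1(z_0)|\le C$ at every Lebesgue point $z_0\in B_{1/2}$. The same argument applies to $u_2$. ∎

### Proof of Theorem 2

After translating and rescaling, we may assume $z_0\in B_{1/2}$. By (15) and (4), $U_{z,r_k}$ converges to a cone $V_z=(w_z,\mu_z)$ at every contact point $z$ near $z_0$. For $r_{k+1}\le r\le r_k$ we have $\|U_{z,r}-V_z\|\le8\|U_{z,r_k}-V_z\|$. So the limit exists as $r\to0$, and Theorem 1 gives the stated modes of convergence.

Suppose $V_{z_0}$ has type $i$. Then, for some $\theta>0$ and some fixed large $m$, the hypotheses of Proposition 9(b) hold at $z_0$ with strict inequalities. By continuity, and because $M_m\le C$, we can arrange that they hold at all nearby contact points. These points therefore have type at least $i$. Moreover, uniformly on the set $\Sigma$ of nearby points of type exactly $i$,
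$$\|V_z\|\simeq1,\qquad\|U_{z,r}-V_z\|\le Cr^\sigma.\tag{16}$$

Let $i=2$. If $z_0\in\partial\Lambda$, there are contact points $z$ arbitrarily close to $z_0$ that lie on the boundary of a disc contained in $\{w>0\}$. At such a point $\mu_z$ vanishes on a half-plane, so $z$ does not have type 2. This contradiction proves statement 1.

Let $i\le1$. For distinct $z,z'\in\Sigma$, put $r=|z-z'|$ and $e=(z'-z)/r$. By (16),
$$\|w_z-w_{z'}(\cdot-e)\|_{L^2(B_2)}\le Cr^\sigma .$$
If $i=1$, let $\mathbf n(z)$ be the normal $\nu$ of $V_z$. If $i=0$, let $\mathbf n(z)=D^2w_z\,\xi$, where $\xi$ is a fixed vector chosen so that $\mathbf n(z_0)\neq0$. In both cases
$$|\mathbf n(z)-\mathbf n(z')|+|\mathbf n(z')\cdot e|\le Cr^\sigma .$$
For $i=0$, this follows by comparing coefficients. For $i=1$, it follows because the map sending $(a,\nu,s)$ to the function $z\mapsto a(z\cdot\nu-s)_+^2$ is an injective $C^1$ immersion into $L^2(B_2)$. It is therefore bi-Lipschitz for $a\simeq1$ and $|s|\le1$.

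Whitney's extension theorem now gives $F\in C^{1,\sigma}$ with $F=0$ and $\nabla F=\mathbf n$ on $\Sigma$. So, near $z_0$, the set $\Sigma$ lies on a $C^{1,\sigma}$ curve. This proves statement 3.

If $i=1$, then $\partial\Lambda\subset\Sigma$ near $z_0$, by statement 1. Each side of the curve therefore lies entirely in $\Lambda$ or entirely in $\{w>0\}$. Since $w_{z_0}\not\equiv0$ and $\mu_{z_0}\not\equiv0$, there is one side of each kind. This proves statement 2. ∎

### Proof of Corollary 3

Let $D_h$ be a difference quotient and let $0\le\zeta\le1$ be a cutoff. For $0<t\le h^2/2$, the functions $u_i+tD_{-h}(\zeta^2D_hu_i)$ are convex combinations of translates of $u_i$, with the same weights for $i=1,2$. They are therefore admissible competitors, and minimality gives
$$\sum_i\int D_h\big(DF_i(\nabla u_i)\big)\cdot\nabla(\zeta^2D_hu_i)\le\sum_i\int f_i\,D_{-h}(\zeta^2D_hu_i).$$
Ellipticity and Young's inequality bound $\sum_i\int\zeta^2|D_h\nabla u_i|^2$ uniformly in $h$. So $u_i\in W^{2,2}_{\rm loc}$.

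Now use the variations $(\varphi,\varphi)$, and $(\varphi,0)$ with $\varphi\ge0$ or with $\varphi$ supported in $\{w>0\}$. They give (1) with $A_i=D^2F_i(\nabla u_i)$. By (2), $\nabla u_i$ is locally Hölder continuous, and hence so is $A_i$. Theorem 1 applies, with suitable new values of $\lambda$ and $\gamma$. ∎
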